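\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Large solutions to cubic NLS systems in 1d]
{Modified scattering for large solutions to defocusing systems of cubic nonlinear Schr\"odinger equations in one space dimension}
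\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonlinear Schr\"odinger system, Modified scattering, Large data, Limit ODE system, Partial regularity}
\subjclass[2020]{Primary 35Q55, Secondary 35B40}

\begin{abstract}
We prove modified scattering in $L^2$ for all solutions with finite energy and variance to the defocusing coupled cubic Schr\"odinger system on the line. The number of components and the masses are arbitrary, and neither smallness, integrability nor miscibility is assumed. The same holds for spinor condensates.
For a general defocusing Hamiltonian cubic system, every such solution is asymptotic to a solution of the limit ODE system, except at velocities where it approaches the unstable set of that system. For two components of equal mass, this set is empty unless there is a linearly unstable standing wave.
\end{abstract}

\maketitle

\section{Introduction}

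We study the large time behavior of solutions of arbitrary size to the coupled cubic nonlinear Schr\"odinger (NLS) system
\begin{equation}\label{E:CNLS}
i\pt_t u_j+\frac1{2m_j}\pt_x^2u_j=\sum_{k=1}^N g_{jk}|u_k|^2u_j,
\qquad t\in\R,\ x\in\R,\ 1\le j\le N,
\end{equation}
where $m_j>0$ and $(g_{jk})$ is a real symmetric matrix. It is the standard model for mixtures of Bose--Einstein condensates and for birefringent optical fibers. It belongs to the class
\begin{equation}\label{E:NLS}
i\pt_t u+\frac12\m^{-1}\pt_x^2u=F(u),\qquad u(0,x)=u_0(x),
\end{equation}
where $u:\R\times\R\to\C^N$, $\m=\diag(m_1,\dots,m_N)$ and $F_j=\pt G/\pt\ol{z_j}$. Throughout, $G$ is a real-valued homogeneous quartic polynomial in $(z,\ol z)$ such that
\[
G(e^{i\theta\m}z)=G(z)\qquad(\theta\in\R,\ z\in\C^N).
\]
We call the system \emph{defocusing} if $G(z)>0$ for $z\ne0$. For \eqref{E:CNLS} we have $G=\frac12\sum g_{jk}|z_j|^2|z_k|^2$. The class \eqref{E:NLS} also contains spinor condensates and systems with four-wave mixing.

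For the single cubic equation on the line, small localized solutions behave like free solutions with a logarithmic phase correction. This modified scattering was found by Ozawa \cite{O} for the final value problem and by Hayashi--Naumkin \cite{HN} for the Cauchy problem. Deift--Zhou \cite{DZ} removed the smallness in the defocusing case by inverse scattering, and treated small perturbations of that equation in \cite{DZ2}. Without using integrability, Cazenave--Naumkin \cite{CN} handled a class of nonvanishing, highly oscillating data. Georgiev--Ozawa \cite{GO} obtained convergence in $L^2$ for large data under an a priori assumption on the $L^\infty$ norm, and a weaker convergence without it. We refer to \cite{KM,SW} for large final data and to \cite{X} for large solutions of the Hartree equation.

For systems, the phase correction is replaced by the flow $\Phi_s$ of the \emph{limit ODE system}
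\begin{equation}\label{E:ODE}
i\frac{dz}{ds}=F(z),\qquad s=\log t .
\end{equation}
Katayama--Sakoda \cite{KS} justified this for small data when the orbits of \eqref{E:ODE} are bounded. For large data, inverse scattering applies to exceptional coefficients, such as those of the Manakov system \cite{M,GL} or of the integrable spinor system \cite{IMW}. To our knowledge, it has been open whether general large solutions of a non-integrable defocusing system exhibit modified scattering, even for \eqref{E:CNLS} with $N=2$.

Systems present two difficulties which the single defocusing equation does not have. The potential energy need not be convex in the densities: if $g_{12}^2>g_{11}g_{22}$, then mixed plane waves are modulationally unstable and the components tend to separate. Moreover, in \eqref{E:NLS} the components may exchange mass, so that no phase correction removes the nonlinearity.

Our starting point is the analysis by Masaki--Segata--Uriya \cite{MSU} of small solutions to the triangular system
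\begin{equation}\label{E:tri}
\left\{
\begin{aligned}
i\pt_tu_1+\tfrac12\pt_x^2u_1&=3\lambda_1|u_1|^2u_1,\\
i\pt_tu_2+\tfrac12\pt_x^2u_2&=\lambda_6(2|u_1|^2u_2+u_1^2\ol{u_2}).
\end{aligned}
\right.
\end{equation}
They determine the profile of $u_2$ from a linear ODE for this profile and its conjugate, whose coefficients are given by the limit orbit of $u_1$. The profile is bounded if $(\lambda_6-\lambda_1)(\lambda_6-3\lambda_1)$ is positive, and it grows at most like $\log t$ if this number is zero. A power of $t$ appears only in the negative case (see also \cite{KMSU}). The trichotomy for the linear ODE does not depend on the amplitude of $u_1$. By contrast, Gronwall's inequality loses a power of $t$ which increases with the amplitude.

We apply this idea to the triangular system formed by a solution of \eqref{E:NLS} and its spatial increment. If the orbits of \eqref{E:ODE} separate slowly, then the linearization around a large orbit grows slowly, uniformly in the frequency. Since no $L^\infty$ bound of the profile is available, we can use this fact only locally. We therefore run a partial regularity argument on shrinking intervals of velocities, and we bound the total length of the intervals on which it fails by the dissipation in the pseudo-conformal law.

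\subsection{Main results}

Let $\Sigma=\{f\in H^1(\R;\C^N)\mid xf\in L^2\}$. The energy and the mass $\int\rho(u)\,dx$, where $\rho(z)=\sum m_j|z_j|^2$, are conserved. By the standard theory \cite{Caz}, each $u_0\in\Sigma$ gives a unique solution $u\in C(\R;\Sigma)$ of \eqref{E:NLS}. We define its profile $w$ by
\begin{equation}\label{E:profile}
u(t,x)=t^{-\frac12}e^{\frac{ix^2}{2t}\m}\,w\Big(t,\frac xt\Big),\qquad t\ge1.
\end{equation}
The flow $\Phi_s$ is global because it preserves $\rho$. Derivatives on $\C^N$ are taken in the real sense.

\begin{definition}
A compact set $\cC\subset\C^N$ is \emph{tame} if it is invariant under $\Phi_s$ for all $s\in\R$ and there is $C_0$ such that
\begin{equation}\label{E:tame}
\|D\Phi_s(z)\|\le C_0e^{|s|/40}\qquad(z\in\cC,\ s\in\R).
\end{equation}
The \emph{unstable set} $\cU$ consists of the points which are interior to no tame set.
\end{definition}

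The set $\cU$ is closed. It does not contain the origin, since $\{\rho\le\eps\}$ is tame for small $\eps$ by Gronwall's inequality. Our main result is the following.

\begin{theorem}\label{T:main}
Suppose that \eqref{E:NLS} is defocusing, and let $u_0\in\Sigma$. Then there exist a set $S\subset\R$ of finite measure and $W\in(L^2\cap L^4)(\R\setminus S;\C^N)$ with the following properties as $t\to\infty$.
\begin{enumerate}
\item $\|w(t)-\Phi_{\log t}(W)\|_{L^2(\R\setminus S)}\to0$.
\item For each $\eps>0$ there is $S_\eps\supset S$ such that $|S_\eps\setminus S|<\eps$ and
\[
\|w(t)-\Phi_{\log t}(W)\|_{L^2(\R\setminus S_\eps)}=O(t^{-\frac1{20}}).
\]
\item If $\cU=\emptyset$, then $S=\emptyset$. Otherwise $\|\dist(w(t),\cU)\|_{L^2(S)}\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The sign of $G$ is used only to obtain
\begin{equation}\label{E:L4}
\sup_{t\ge1}t^{\frac14}\|u(t)\|_{L^4}<\infty .
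\end{equation}
For any $G$, the theorem holds for all solutions in $\Sigma$ which satisfy \eqref{E:L4}. Negative times are treated by time reversal.
\end{remark}

For \eqref{E:CNLS} there is no exceptional set, which answers the question raised above.

\begin{theorem}\label{T:CNLS}
Suppose that $\sum g_{jk}r_jr_k>0$ for all $r\in[0,\infty)^N\setminus\{0\}$. For every $u_0\in\Sigma$ there exists $W\in L^2\cap L^4$ such that the solution of \eqref{E:CNLS} satisfies
\[
u_j(t,x)=t^{-\frac12}W_j\Big(\frac xt\Big)
\exp\bigg(\frac{im_jx^2}{2t}-i\sum_{k=1}^Ng_{jk}\Big|W_k\Big(\frac xt\Big)\Big|^2\log t\bigg)+o(1)
\]
in $L^2(\R)$ as $t\to\infty$, for $1\le j\le N$.
\end{theorem}

\begin{remark}
In the integrable case $N=1$, a stronger conclusion is known from \cite{DZ}. Already in that case the weight in $\Sigma$ cannot simply be dropped \cite{Ch}.
\end{remark}

We next consider two components with an arbitrary Hamiltonian coupling. Let $N=2$ and $m_1=m_2$. A \emph{standing wave} is a point $z\ne0$ with $F(z)=\omega z$ for some $\omega\in\R$. At such a point $D\Phi_s(z)=e^{-i\omega s}e^{sL}$, where $L=-i(DF(z)-\omega)$. We call $z$ \emph{unstable} if the real-linear map $L$ has an eigenvalue with positive real part. Let $\Gamma$ be the set of values of $G(z)/|z|^4$ at unstable standing waves.

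\begin{theorem}\label{T:two}
Let $N=2$ and $m_1=m_2$, and suppose that \eqref{E:NLS} is defocusing. Then $\Gamma$ is finite and
\begin{equation}\label{E:cone}
\cU\subset\{z\neq0\mid G(z)/|z|^4\in\Gamma\}.
\end{equation}
In particular, if there is no unstable standing wave, then Theorem \ref{T:main} holds with $S=\emptyset$ for all $u_0\in\Sigma$. If $|S|>0$, then the set $Z$ of standing waves in $\cU$ is nonempty and
\begin{equation}\label{E:mean}
\lim_{T\to\infty}\frac1{\log T}\int_1^T\|\dist(w(t),Z)\|_{L^2(S)}^2\frac{dt}t=0 .
\end{equation}
\end{theorem}

\begin{remark}
Two questions are left open. When $\cU\ne\emptyset$, we do not prove that $w$ follows a single orbit of \eqref{E:ODE} at the velocities in $S$. We also do not prove the uniform decay $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$. The exponents $1/40$ and $1/20$ have not been optimized.
\end{remark}

In Section 2 we prove Theorem \ref{T:main}. Theorems \ref{T:CNLS} and \ref{T:two} are deduced in Section 3. Appendix A applies the results to spinor condensates and to four-wave mixing.

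\section{Proof of Theorem \ref{T:main}.}

By the invariance and the homogeneity of $G$, the profile $w\in C([1,\infty);H^1)$ solves
\begin{equation}\label{E:w}
i\pt_tw+\frac1{2t^2}\m^{-1}\pt_y^2w=\frac1tF(w).
\end{equation}
This equation is invariant under translations in $y$ and under the scaling
\begin{equation}\label{E:scale}
w(t,y)\mapsto w(Tt,T^{-\frac12}y).
\end{equation}
We begin with consequences of the pseudo-conformal law of Ginibre--Velo \cite{GV}.

\begin{lemma}[A priori bounds]\label{L:apriori}
If the system is defocusing, or if \eqref{E:L4} holds, then
\begin{equation}\label{E:apriori}
\sup_{t\ge1}\Big(\frac1t\|\pt_yw\|_{L^2}^2+\|w\|_{L^4}^4\Big)+\int_1^\infty\|\pt_yw\|_{L^2}^2\frac{dt}{t^2}<\infty,
\end{equation}
and there is $C=C(w)$ such that
\begin{equation}\label{E:cont}
\|w(t')-w(t)\|_{L^2}^2\le C\log(t'/t)\qquad(1\le t\le t').
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{L:apriori}}]
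Pairing \eqref{E:w} with $t\pt_tw$ gives
\[
\frac d{dt}\bigg(\frac1{2t}\|\m^{-\frac12}\pt_yw\|_{L^2}^2+\int G(w)\,dy\bigg)=-\frac1{2t^2}\|\m^{-\frac12}\pt_yw\|_{L^2}^2
\]
for $H^2$ solutions, and by approximation for $H^1$ solutions. Since $\|w\|_{L^4}^4=t\|u\|_{L^4}^4$, this yields \eqref{E:apriori} under either assumption. By the conservation of mass and \eqref{E:w},
\begin{align*}
\int\rho(w(t')-w(t))\,dy&=-2\Re\int_t^{t'}\langle\pt_\tau w(\tau),\m w(t)\rangle\,d\tau\\
&\lesssim\int_t^{t'}\Big(\frac1\tau\|\pt_yw(\tau)\|_{L^2}\|\pt_yw(t)\|_{L^2}+\|w(\tau)\|_{L^4}^3\|w(t)\|_{L^4}\Big)\frac{d\tau}\tau .
\end{align*}
Hence \eqref{E:cont} follows from \eqref{E:apriori}.
\end{proof}

In the next three lemmas we fix a tame set $\cC$ and write $z(t)=\Phi_{\log t}(z_0)$ with $z_0\in\cC$. This is a solution of \eqref{E:w} which is constant in $y$. Unless indicated otherwise, constants depend only on $\m$, $G$ and $\cC$.

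The following lemma contains the idea taken from \cite{MSU}. For the single equation, Fourier modes of the linearization around a constant were analyzed by Banica--Vega \cite{BV}; see also \cite{KM}.

\begin{lemma}[Linearized system]\label{L:lin}
The propagator $V(t,t')$ of
\begin{equation}\label{E:lin}
i\pt_t\phi+\frac1{2t^2}\m^{-1}\pt_y^2\phi=\frac1tDF(z(t))\phi
\end{equation}
satisfies $\|V(t,t')\|_{L^2\to L^2}\lesssim(t/t')^{1/40}$ for $1\le t'\le t$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{L:lin}}]
Identify $\C^N$ with $\R^{2N}$. Then $V(t,t')$ is a Fourier multiplier with a real matrix symbol. In the variable $s=\log t$, its symbol at $\xi$ is the propagator of
\begin{equation}\label{E:mode}
i\dot\psi=\nu(s)\m^{-1}\psi+A(s)\psi+B(s)\ol\psi,\qquad \nu(s)=\tfrac12\xi^2e^{-s}.
\end{equation}
Here $A=(\pt_{\ol{z_j}}\pt_{z_k}G)$ is Hermitian, $B=(\pt_{\ol{z_j}}\pt_{\ol{z_k}}G)$, and both are evaluated at $z(e^s)$. The matrices $A$, $B$ and $\dot B$ are bounded. By Plancherel's theorem it suffices to estimate solutions of \eqref{E:mode} uniformly in $\xi$.

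We have $\frac d{ds}|\psi|^2=2\Im\sum B_{jk}\ol{\psi_j\psi_k}$ and
\[
\frac d{ds}\ol{\psi_j\psi_k}=i\nu\,(m_j^{-1}+m_k^{-1})\ol{\psi_j\psi_k}+O(|\psi|^2).
\]
For $\xi\neq0$, the quantity
\[
Q=|\psi|^2+\frac2\nu\Re\sum_{j,k}\frac{B_{jk}\ol{\psi_j\psi_k}}{m_j^{-1}+m_k^{-1}}
\]
therefore satisfies $|\dot Q|\lesssim\nu^{-1}|\psi|^2$. Fix $\nu_0$ so large that $\frac12|\psi|^2\le Q\le2|\psi|^2$ when $\nu\ge\nu_0$. Since $\int_{\{\nu\ge\nu_0\}}\nu^{-1}ds\le\nu_0^{-1}$, the propagator is uniformly bounded on the interval $\{\nu\ge\nu_0\}$.

On the interval $\{\nu\le\nu_0\}$ we treat $\nu\m^{-1}\psi$ as a perturbation. The unperturbed propagator is $D\Phi_{s-s'}(z(e^{s'}))$, so \eqref{E:tame} gives
\[
e^{-\frac s{40}}|\psi(s)|\lesssim e^{-\frac{s'}{40}}|\psi(s')|+\int_{s'}^s\nu(\sigma)e^{-\frac\sigma{40}}|\psi(\sigma)|\,d\sigma .
\]
Since $\int_{\{\nu\le\nu_0\}}\nu\,ds\le\nu_0$, Gronwall's inequality yields $|\psi(s)|\lesssim e^{(s-s')/40}|\psi(s')|$. Composing the two bounds, we obtain the lemma.
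\end{proof}

The radius of an interval $I$ is half of its length, and $cI$ denotes the concentric interval with $c$ times the radius.

\begin{lemma}[Local bound for differences]\label{L:diff}
Let $I$ have radius $r\ge1$, and let $w_1,w_2\in C([1,T];H^1_{\rm loc})$ solve \eqref{E:w}. Suppose that $\eps(t)=\max_j\|w_j(t)-z(t)\|_{L^\infty(2I)}$ satisfies
\begin{equation}\label{E:close}
\int_1^T(\eps+\eps^2)\frac{dt}t\le1 .
\end{equation}
Then $v=w_1-w_2$ satisfies, for $1\le t\le T$,
\[
\|v(t)\|_{L^2(I)}^2\lesssim t^{\frac1{20}}\bigg(\|v(1)\|_{L^2(2I)}^2+\frac1{r^2}\int_1^t\|\pt_yv\|_{L^2(2I)}^2\frac{d\tau}{\tau^2}\bigg).
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{L:diff}}]
Take $\chi\in C_c^\infty(2I)$ with $\chi=1$ on $I$ and $|\chi^{(k)}|\lesssim r^{-k}$ for $k\le2$. Then $\phi=\chi v$ solves \eqref{E:lin} with the source term
\[
f=\frac\chi t\big(F(w_1)-F(w_2)-DF(z)v\big)+\frac1{2t^2}\m^{-1}(2\chi'\pt_yv+\chi''v).
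\]
The first bracket is $O((\eps+\eps^2)|v|)$ on $2I$. Also,
$\|v\|_{L^2(2I)}\lesssim\|v\|_{L^2(I)}+r\|\pt_yv\|_{L^2(2I)}$. Hence
\[
\|f\|_{L^2}\lesssim\Big(\frac{\eps+\eps^2}t+\frac1{t^2}\Big)\|\phi\|_{L^2}+\frac1{rt^2}\|\pt_yv\|_{L^2(2I)}.
\]
Duhamel's formula, Lemma \ref{L:lin} and Gronwall's inequality give
\[
t^{-\frac1{40}}\|\phi(t)\|_{L^2}\lesssim\|\phi(1)\|_{L^2}+\frac1r\int_1^t\|\pt_yv\|_{L^2(2I)}\frac{d\tau}{\tau^2}.
\]
We conclude by the Cauchy--Schwarz inequality.
\end{proof}

Let $f_I$ be the mean of $f$ over $I$ and $\Delta_hf=f(\cdot+h)-f$. We measure oscillation by the $H^{1/4}$ seminorm
\[
[f]_I^2=\int_I\int_I\frac{|f(y)-f(y')|^2}{|y-y'|^{3/2}}\,dy\,dy'
=2\int_0^{|I|}\|\Delta_hf\|_{L^2(I\cap(I-h))}^2\frac{dh}{h^{3/2}} .
\]
The definition and the bound $\|\Delta_hf\|_{L^2(I\cap(I-h))}\le h\|f'\|_{L^2(I)}$ give
\begin{equation}\label{E:poin}
\|f-f_I\|_{L^2(I)}^2\le|I|^{\frac12}[f]_I^2,\qquad[f]_I^2\le2|I|^{\frac32}\|f'\|_{L^2(I)}^2 .
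\end{equation}
If $I$ has radius $r\ge1$, they also give
\begin{equation}\label{E:split}
[f]_I^2\le2\int_{1/r}^{2r}\|\Delta_hf\|_{L^2(I)}^2\frac{dh}{h^{3/2}}+2r^{-\frac32}\|f'\|_{L^2(I)}^2 .
\end{equation}
For such $I$ we further have
\begin{equation}\label{E:sob}
\|f\|_{L^\infty(I)}^2\lesssim\|f\|_{L^2(I)}^2+r^{\frac12}[f]_I^2+r^{-1}\|f'\|_{L^2(I)}^2 .
\end{equation}
Indeed, given $y\in I$, bisect $I$ repeatedly, keeping a half which contains $y$, until the length lies in $(1/r,2/r]$. By \eqref{E:poin}, the means over an interval $I'$ and over its half differ by $O(|I'|^{-1/4}[f]_I)$. These differences add up to $O(r^{1/4}[f]_I)$. The last mean differs from $f(y)$ by $O(r^{-1/2}\|f'\|_{L^2(I)})$.

In the next lemma the interval may be arbitrarily long, and the kinetic energy is assumed to be small only on average over it.

\begin{lemma}[Short time bounds]\label{L:short}
There is a constant $C_1$, and for each $M\ge2$ there are constants $\eta_M,C_M>0$, with the following property. Let $w\in C([1,M];H^1)$ solve \eqref{E:w}, and let $J$ have radius $K\ge1$. Put
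\begin{gather*}
\mu(y)=\frac1M|\pt_yw(M,y)|^2+\int_1^M|\pt_yw(t,y)|^2\frac{dt}{t^2},\\
a=K^{\frac12}[w(1)]_{15J}^2,\qquad\kappa=\frac1K\int_{15J}\mu\,dy .
\end{gather*}
If $z_0:=w(1)_J\in\cC$ and $a+\kappa\le\eta_M$, then
\begin{align}
K^{\frac12}[w(M)]_{2J}^2&\le C_1M^{\frac1{20}}a+C_M\kappa,\label{E:short1}\\
\sup_{1\le t\le M}\|w(t)-z(t)\|_{L^2(J)}^2&\le C_M(a+\kappa).\label{E:short2}
\end{align}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{L:short}}]
We may assume $J=(-K,K)$. By the weak type estimate for the Hardy--Littlewood maximal function of $\mu\mathbf 1_{15J}$, there are $p\in[-10K,-9K]$ and $q\in[9K,10K]$ at which this maximal function is $O(\kappa)$. For $x\in[p,q]$, let $I_x$ be the interval with center $x$ and radius
\[
r_x=\max\{1,\tfrac1{10}\dist(x,\{p,q\})\}.
\]
We call the intervals $I_x$ and $2J$ \emph{admissible}. Note that $4I_x$ lies within distance $14r_x$ of $p$ or of $q$. Hence every admissible interval $I$, of radius $r$, satisfies
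\begin{equation}\label{E:adm}
1\le r\le2K,\qquad4I\subset15J,\qquad\int_{4I}\mu\,dy\lesssim r\kappa .
\end{equation}

Let $\psi=w-z$ and
\[
X(T)=\sup_{x\in[p,q]}\int_1^T\|\psi(t)\|_{L^\infty(I_x)}^2\,dt .
\]
This function is continuous on $[1,M]$ because $\psi$ is bounded, and $X(1)=0$. We claim that
\begin{equation}\label{E:enlarge}
\int_1^T\|\psi(t)\|_{L^\infty(4I)}^2\,dt\lesssim X(T)+M^2\kappa
\end{equation}
for every admissible $I$. If $r=1$, this follows from \eqref{E:adm} and
\[
\|\psi\|_{L^\infty(4I)}\le\|\psi\|_{L^\infty(I)}+C\|\pt_yw\|_{L^2(4I)}.
\]
If $r>1$, then $4I\subset[p,q]$ and $r_x\ge r/20$ for all $x\in4I$. Thus a bounded number of intervals $I_x$ cover $4I$, and the claim follows again.

Choose $\eta'=\eta'(M)>0$ so that the left side of \eqref{E:enlarge} is at most $1/4$ whenever $X(T)\le\eta'$ and $\kappa\le\eta'$. Suppose that these two bounds hold, and let $I$ be admissible. Then \eqref{E:close} is satisfied by the pair $(w,z)$ and by the pairs $(w(\cdot+h),w)$ with $0<h\le2r$.

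By \eqref{E:poin}, we have $\|\psi(1)\|_{L^2(15J)}^2\lesssim a$. Lemma \ref{L:diff} and \eqref{E:adm} give, for $t\le T$,
\begin{align}
\|\psi(t)\|_{L^2(I)}^2&\lesssim M^{\frac1{20}}(a+\kappa),\label{E:psi}\\
\|\Delta_hw(t)\|_{L^2(I)}^2&\lesssim M^{\frac1{20}}\big(\|\Delta_hw(1)\|_{L^2(2I)}^2+r^{-1}\kappa\big).\notag
\end{align}
We insert the second bound into \eqref{E:split}. Since
\[
\int_0^{2r}\|\Delta_hw(1)\|_{L^2(2I)}^2\frac{dh}{h^{3/2}}\le[w(1)]_{4I}^2,\qquad\int_{1/r}^\infty\frac{dh}{h^{3/2}}=2r^{\frac12},
\]
we obtain
\begin{equation}\label{E:semi}
r^{\frac12}[w(t)]_I^2\lesssim M^{\frac1{20}}(a+\kappa)+r^{-1}\|\pt_yw(t)\|_{L^2(I)}^2 .
\end{equation}

Now apply \eqref{E:sob} to $\psi(t)$ on $I_x$ and integrate in time. By \eqref{E:adm}, \eqref{E:psi} and \eqref{E:semi},
\[
X(T)\lesssim M^2(a+\kappa).
\]
If $\eta_M\le\eta'$ is small enough, this gives $X(T)\le\eta'/2$. By continuity, the above estimates hold with $T=M$. Taking $I=2J$ in \eqref{E:semi} and \eqref{E:psi}, we get \eqref{E:short1} and \eqref{E:short2}.
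\end{proof}

We iterate this lemma by a stopping time argument, in the manner of partial regularity theory (compare \cite{CKN}). At time $t$ we use intervals of radius $t^{-2/5}$. They shrink fast enough for the average of $a$ to contract. They are also much longer than the dispersive scale $t^{-1/2}$, and this produces the rate of convergence.

\begin{lemma}[Long time bounds]\label{L:long}
Let $\cK\subset\C^N\setminus\cU$ be compact. There are $M\ge3$ and $C$, depending only on $\m$, $G$ and $\cK$, with the following property. Let $t_0\ge1$, let $w\in C([t_0,\infty);H^1)$ solve \eqref{E:w}, and put $t_k=M^kt_0$. If
\[
\cE(t_0):=\sum_{k\ge0}\frac1{t_k}\|\pt_yw(t_k)\|_{L^2}^2+\int_{t_0}^\infty\|\pt_yw\|_{L^2}^2\frac{dt}{t^2}<\infty,
\]
then there are a measurable set $\Omega$ and a measurable $W:\Omega\to\C^N$ such that
\begin{gather}
|\{y\notin\Omega\mid w(t_0,y)\in\cK\}|\le C\cE(t_0),\label{E:long1}\\
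\|w(t)-\Phi_{\log t}(W)\|_{L^2(\Omega)}^2\le C\cE(t_0)(t/t_0)^{-\frac1{10}}\qquad(t\ge t_0).\label{E:long2}
\end{gather}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{L:long}}]
The scaling \eqref{E:scale} with $T=t_0$ multiplies measures, squared $L^2$ norms and $\cE$ by the same factor $t_0^{1/2}$. The shift in $\log t$ can be absorbed in $W$. We may therefore assume $t_0=1$, and we write $\cE=\cE(1)$.

A finite union of tame sets is tame. Hence there are $\delta>0$ and a tame set $\cC$ containing the closed $3\delta$-neighborhood of $\cK$. We shall use the following fact: if
\[
\dist(\zeta,\cK)\le2\delta,\qquad s\ge0,\qquad C_0e^{\frac s{40}}|z-\Phi_s(\zeta)|<\delta,
\]
then
\begin{equation}\label{E:pull}
|\Phi_{-\sigma}(z)-\Phi_{s-\sigma}(\zeta)|\le C_0e^{\frac\sigma{40}}|z-\Phi_s(\zeta)|\qquad(0\le\sigma\le s).
\end{equation}
To see this, move a point along the segment from $\Phi_s(\zeta)$ to $z$. As long as its image under $\Phi_{-s}$ is within distance $\delta$ of $\zeta$, the point lies in $\cC$ by invariance. By \eqref{E:tame}, the image cannot reach the distance $\delta$. Thus the whole segment lies in $\cC$, and \eqref{E:pull} follows from \eqref{E:tame}.

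Fix $M=n^5$, where the integer $n\ge4$ is so large that $15C_1M^{-1/20}\le1/2$. From now on, constants may depend on $M$. The \emph{cells} of generation $k$ are the intervals $2t_k^{-2/5}[j,j+1)$, $j\in\mathbb Z$. Each cell is the union of $n^2$ cells of the next generation, called its children. For a cell $J$ of generation $k$ we put
\begin{gather*}
\mu_k=\frac1{t_{k+1}}|\pt_yw(t_{k+1})|^2+\int_{t_k}^{t_{k+1}}|\pt_yw|^2\frac{dt}{t^2},\\
a(J)=t_k^{\frac3{10}}[w(t_k)]_{15J}^2,\qquad\kappa(J)=t_k^{\frac25}\int_{15J}\mu_k\,dy,\\
\beta(J)=(a(J)+\kappa(J))^{\frac12},\qquad\zeta_J=\Phi_{-\log t_k}\big(w(t_k)_J\big).
\end{gather*}
After the scaling \eqref{E:scale} with $T=t_k$, the cell has radius $K=t_k^{1/10}$, and $a(J)$, $\kappa(J)$ are the quantities $a$, $\kappa$ of Lemma \ref{L:short}.

Let $\eta\in(0,\eta_M]$ be chosen below. A cell of generation $0$ is a \emph{candidate} if $\dist(\zeta_J,\cK)\le\delta$. A candidate is \emph{good} if $\beta(J)^2\le\eta$. The candidates of generation $k+1$ are the children of the good cells of generation $k$. Let $\Omega$ be the set of points which lie in a good cell of every generation.

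Let $J$ be a good cell of generation $k$ such that
\begin{equation}\label{E:stay}
\dist(\zeta_J,\cK)\le2\delta .
\end{equation}
Then $w(t_k)_J\in\cC$, and Lemma \ref{L:short} gives
\begin{gather}
t_k^{\frac3{10}}[w(t_{k+1})]_{2J}^2\le C_1M^{\frac1{20}}a(J)+C_M\kappa(J),\label{E:cell1}\\
\|w(t)-\Phi_{\log t}(\zeta_J)\|_{L^2(J)}^2\le C_M|J|\,t_k^{-\frac1{10}}\beta(J)^2\qquad(t_k\le t\le t_{k+1}).\label{E:cell2}
\end{gather}
In particular, with $C_2=nC_M^{1/2}$, each child $J'$ of $J$ satisfies
\[
|w(t_{k+1})_{J'}-\Phi_{\log t_{k+1}}(\zeta_J)|\le C_2t_k^{-\frac1{20}}\beta(J).
\]
We choose $\eta$ so that
\begin{equation}\label{E:eta}
C_0C_2\eta^{\frac12}\sum_{k\ge0}t_{k+1}^{\frac1{40}}t_k^{-\frac1{20}}<\delta .
\end{equation}
Then \eqref{E:pull} applies with $s=\log t_{k+1}$ and yields
\begin{equation}\label{E:child}
|\Phi_{\log t}(\zeta_{J'})-\Phi_{\log t}(\zeta_J)|\le C_0C_2\Big(\frac{t_{k+1}}t\Big)^{\frac1{40}}t_k^{-\frac1{20}}\beta(J)\qquad(1\le t\le t_{k+1}).
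\end{equation}
Take $t=1$ and sum over the ancestors of a cell. By \eqref{E:eta} and induction on the generation, \eqref{E:stay} holds for all candidates. Hence \eqref{E:cell1}, \eqref{E:cell2} and \eqref{E:child} hold for all good cells.

Next we estimate the discarded cells. Let $A_k=\sum|J|a(J)$, where the sum is over the candidates of generation $k$. For the children $J'$ of a good cell $J$, the intervals $15J'$ lie in $2J$ and overlap at most $15$ times. By \eqref{E:cell1} and the choice of $M$,
\[
\sum_{J'}|J'|a(J')\le15M^{-\frac25+\frac3{10}}|J|\,t_k^{\frac3{10}}[w(t_{k+1})]_{2J}^2\le\tfrac12|J|a(J)+C|J|\kappa(J).
\]
The sum of $|J|\kappa(J)$ over all cells of generation $k$ equals $30\|\mu_k\|_{L^1}$. Therefore
\[
A_{k+1}\le\tfrac12A_k+C\|\mu_k\|_{L^1}.
\]
Moreover, $A_0\lesssim\|\pt_yw(1)\|_{L^2}^2$ by \eqref{E:poin}, and $\sum_k\|\mu_k\|_{L^1}\le\cE$. It follows that
\begin{equation}\label{E:pack}
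\sum_{J\ \text{candidate}}|J|\beta(J)^2\lesssim\cE,
\end{equation}
where the sum runs over all generations. So the candidates which are not good have total length $O(\cE)$. If $w(1,y)\in\cK$ and the cell $J\ni y$ of generation $0$ is not a candidate, then $|w(1,y)-w(1)_J|>\delta$. By \eqref{E:poin} and Chebyshev's inequality, such points also form a set of measure $O(\cE)$. This proves \eqref{E:long1}.

For $y\in\Omega$, write $\zeta_k(y)=\zeta_J$ and $\beta_k(y)=\beta(J)$, where $J\ni y$ has generation $k$. By \eqref{E:child}, $\zeta_k$ converges uniformly on $\Omega$ to a function $W$. By \eqref{E:pack}, $\|\beta_k\|_{L^2(\Omega)}\lesssim\cE^{1/2}$. For $t\in[t_k,t_{k+1}]$, we conclude from \eqref{E:cell2}, \eqref{E:child} and \eqref{E:pack} that
\[
\|w(t)-\Phi_{\log t}(W)\|_{L^2(\Omega)}\lesssim\cE^{\frac12}\bigg(t_k^{-\frac1{20}}+\sum_{j\ge k}\Big(\frac{t_{j+1}}t\Big)^{\frac1{40}}t_j^{-\frac1{20}}\bigg)\lesssim\cE^{\frac12}t^{-\frac1{20}}.
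\]
This is \eqref{E:long2}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T:main}}]
Exhaust $\C^N\setminus\cU$ by compact sets $\cK_l$ such that $\cK_1$ is a neighborhood of $0$ and $\cK_{l+1}$ is a neighborhood of $\cK_l$. Let $\cE_l$ be the quantity of Lemma \ref{L:long} associated with $\cK_l$. For $t\ge1$ and $0<\theta\le1$, the intervals $M^k[t,e^\theta t]$ are disjoint. Averaging with respect to $dt_0/t_0$, we find $t_0\in[t,e^\theta t]$ such that
\begin{equation}\label{E:t0}
\cE_l(t_0)\le(1+\theta^{-1})\int_t^\infty\|\pt_yw\|_{L^2}^2\frac{d\tau}{\tau^2}.
\end{equation}
The right side is finite and tends to zero as $t\to\infty$, by Lemma \ref{L:apriori}.

For each pair $(l,t_0)$ with $\cE_l(t_0)<\infty$, Lemma \ref{L:long} provides a set $\Omega$. Since Lebesgue measure is $\sigma$-finite, there is a sequence $\Omega_1,\Omega_2,\dots$ of these sets whose union contains each of the others up to a null set. We may assume that $\Omega_1$ comes from $l=1$. Then $\R\setminus\Omega_1$ has finite measure, by \eqref{E:long1} and $w(t_0)\in L^2$. Put
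\[
S=\R\setminus\bigcup_j\Omega_j,
\]
and let $W(y)$ be the value provided by the first set $\Omega_j$ which contains $y$. Property (2) follows from \eqref{E:long2}, with $S_\eps$ the complement of a sufficiently large finite union of the $\Omega_j$.

Since $\Phi_s$ preserves $\rho$, property (2), Fatou's lemma and the bounds of $w$ in $L^2$ and $L^4$ show that $W\in L^2\cap L^4$. H\"older's inequality then gives
\[
\sup_{t\ge1}\|w(t)-\Phi_{\log t}(W)\|_{L^2(S_\eps\setminus S)}\le C(w)\,\eps^{\frac14},
\]
and (1) follows from (2).

To prove (3), fix $l$ and $\theta$, and choose $t_0$ as in \eqref{E:t0} for the index $l+1$. If $w(t,y)\in\cK_l$, then either $w(t_0,y)\in\cK_{l+1}$, or $|w(t_0,y)-w(t,y)|$ exceeds a positive constant depending on $l$. By \eqref{E:long1} and \eqref{E:cont},
\[
|\{y\in S\mid w(t,y)\in\cK_l\}|\le C(l,w)\big(\cE_{l+1}(t_0)+\theta\big).
\]
Letting $t\to\infty$ and then $\theta\to0$, we see that the left side tends to zero. We also have $|\{|w(t)|>R\}|\le C(w)R^{-2}$ for all $t$ and $R$.

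If $\cU=\emptyset$, then every ball lies in some $\cK_l$. Hence $|S|=0$, and we may replace $S$ by the empty set. If $\cU\ne\emptyset$, then every set $\{|z|\le R,\ \dist(z,\cU)\ge1/R\}$ lies in some $\cK_l$. Hence $\dist(w(t),\cU)\to0$ in measure on $S$. Since $|S|<\infty$ and $w$ is bounded in $L^4$, the convergence holds in $L^2(S)$.
\end{proof}

\section{Proofs of Theorems \ref{T:CNLS} and \ref{T:two}.}

Both proofs reduce to a study of the limit ODE system.

\begin{proof}[{\bf Proof of Theorem \ref{T:CNLS}}]
The system is defocusing, and
\[
\Phi_s(z)_j=z_j\exp\Big(-is\sum_kg_{jk}|z_k|^2\Big).
\]
Hence $\|D\Phi_s\|\le C_R(1+|s|)$ on the invariant set $\{\rho\le R\}$, for every $R$. Thus $\cU=\emptyset$, and the assertion follows from Theorem \ref{T:main} and \eqref{E:profile}.
\end{proof}

In the rest of this section, $N=2$ and $m_1=m_2$. The map $P(z)=(|z|^2,G(z))$ is conserved by $\Phi_s$, and $\Phi_s$ commutes with multiplication by $e^{i\theta}$. We call $z\ne0$ \emph{regular} if it is not a standing wave. The gradients of the components of $P$ are $2z$ and $2F(z)$, and $\Im(\ol z\cdot F(z))=0$. Therefore, at a regular point, $DP(z)$ has rank two and
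\begin{equation}\label{E:ker}
\ker DP(z)=\R\,iz+\R\,iF(z).
\end{equation}

We use two results from ergodic theory for a smooth flow on a compact invariant set $\cC$. By Schreiber \cite{Sch}, the limit of $s^{-1}\log\max_\cC\|D\Phi_s\|$ as $s\to\infty$ is the supremum of the top Lyapunov exponents of the ergodic invariant probability measures on $\cC$. By Oseledets \cite{Os}, if such a measure has top exponent $\gamma$, then for almost every $z$ there is $\xi\neq0$ with
\begin{equation}\label{E:osel}
\lim_{s\to\pm\infty}s^{-1}\log|D\Phi_s(z)\xi|=\gamma .
\end{equation}

\begin{lemma}[Criterion for tameness]\label{L:crit}
A compact invariant set $\cC\subset\C^2$ which contains no unstable standing wave is tame.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{L:crit}}]
The matrix $D\Phi_s(z)$ is symplectic, so it has the same norm as its inverse. Hence it suffices to prove \eqref{E:tame} for $s\ge0$. If this fails, the two results above give $z\in\cC$ and $\xi\ne0$ satisfying \eqref{E:osel} with $\gamma>0$. At the origin and at the standing waves in $\cC$, the matrix $D\Phi_s$ grows at most polynomially. So $z$ is regular.

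Letting $s\to-\infty$ in the identity $DP(z)\xi=DP(\Phi_s(z))D\Phi_s(z)\xi$, we get $DP(z)\xi=0$. By \eqref{E:ker}, $\xi=c_1iz+c_2iF(z)$ with real $c_1,c_2$. Both vector fields are preserved by the flow, so
\[
D\Phi_s(z)\xi=c_1i\Phi_s(z)+c_2iF(\Phi_s(z)).
\]
This is bounded in $s$, which contradicts $\gamma>0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T:two}}]
The standing waves on the unit sphere are the critical points of $G$ on that sphere. A polynomial on a sphere has finitely many critical values, so $\Gamma$ is finite. Let $z\ne0$ and $G(z)/|z|^4\notin\Gamma$. For small $\eps$, the set $\{|P-P(z)|\le\eps\}$ is a compact invariant neighborhood of $z$ without unstable standing waves. Lemma \ref{L:crit} shows that $z\notin\cU$. This proves \eqref{E:cone}.

We next show that a regular point $z$ which is recurrent for $\Phi_s$ does not belong to $\cU$. The set $O=\{e^{i\theta}\Phi_s(z)\mid\theta,s\in\R\}$ consists of regular points. By \eqref{E:ker} and the implicit function theorem, $O$ is open in the level set $\{P=P(z)\}$. For the same reason, the points of this level set close to $z$ have the form $e^{i\theta}\Phi_s(z)$ with $|s|\le1$. Recurrence therefore gives $\Phi_s(z)=e^{i\theta}z$ for some $s>0$ and $\theta$, so $O$ is compact.

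Choose a bounded open set $D\supset O$ whose closure consists of regular points and meets the level set only in $O$. For small $\eps$ we have $|P-P(z)|>\eps$ on $\pt D$. Then $D\cap\{|P-P(z)|\le\eps\}$ is a compact invariant neighborhood of $z$. It is tame by Lemma \ref{L:crit}, so $z\notin\cU$.

Suppose now that $|S|>0$. Let $\pi_T$ be the image under $w$ of the probability measure $(|S|\log T)^{-1}t^{-1}dt\,dy$ on $[1,T]\times S$. The fourth moments of $\pi_T$ are bounded by \eqref{E:apriori}. Let $\pi$ be a weak limit along a sequence $T\to\infty$. It is a probability measure, and it is supported in $\cU$ by Theorem \ref{T:main}.

For $f\in C_c^\infty(\C^2)$, put $\mathcal Xf(z)=Df(z)(-iF(z))$. For $\varphi\in C_c^\infty(\R)$, equation \eqref{E:w} and an integration by parts give
\[
\frac d{dt}\int\varphi f(w)\,dy=\frac1t\int\varphi\,\mathcal Xf(w)\,dy+O\big(t^{-2}\|\pt_yw\|_{L^2}^2+t^{-2}\|\pt_yw\|_{L^2}\big).
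\]
The remainder is integrable in time by \eqref{E:apriori}. We integrate over $[1,T]$, divide by $\log T$, and let $T\to\infty$. Approximating $\mathbf 1_S$ by $\varphi$ in $L^1$, we obtain $\int\mathcal Xf\,d\pi=0$. Applied to $f\circ\Phi_s$, this shows that $\pi$ is invariant.

By the Poincar\'e recurrence theorem, $\pi$-almost every point is recurrent. Hence $\pi$ is concentrated on $Z$, and $Z\ne\emptyset$. Since this holds for every weak limit and the fourth moments are bounded, $\int\dist(\cdot,Z)^2\,d\pi_T\to0$. This is \eqref{E:mean}.
\end{proof}

\appendix
\section{Examples}

We give two non-integrable families in which the components exchange mass. In both, $\m$ is the identity matrix.

\subsection{Spinor condensates}
Let $T_1,T_2,T_3$ be the Hermitian $3\times3$ matrices of spin one, so that $[T_a,T_b]=i\sum_c\epsilon_{abc}T_c$. Put $\sigma_a(z)=z^*T_az$ and
\[
G(z)=\frac{c_0}2|z|^4+\frac{c_2}2\sum_a\sigma_a(z)^2 .
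\]
Then $F(z)=H(z)z$ with $H(z)=c_0|z|^2+c_2\sum_a\sigma_a(z)T_a$. Since $\sum_a\sigma_a^2\le|z|^4$, the system is defocusing if $c_0>0$ and $c_0+c_2>0$.

Along \eqref{E:ODE} we have $\dot\sigma_b=iz^*[H,T_b]z=-c_2\sum_{a,c}\epsilon_{abc}\sigma_a\sigma_c=0$. Hence $\Phi_s(z)=e^{-isH(z)}z$. As $H$ is Hermitian, $\|D\Phi_s\|\le C_R(1+|s|)$ for $|z|\le R$, and so $\cU=\emptyset$. Thus, in the above range of $c_0$ and $c_2$, every solution with $u_0\in\Sigma$ satisfies
\[
u(t,x)=t^{-\frac12}e^{\frac{ix^2}{2t}}e^{-iH(W(\frac xt))\log t}\,W\Big(\frac xt\Big)+o(1)\qquad\text{in }L^2(\R).
\]

\subsection{Four-wave mixing}
Let $a_1,a_2>0$ and $b\ge|c|>0$. Then the system
\[
\left\{
\begin{aligned}
i\pt_tu_1+\tfrac12\pt_x^2u_1&=(a_1|u_1|^2+b|u_2|^2)u_1+c\,\ol{u_1}u_2^2,\\
i\pt_tu_2+\tfrac12\pt_x^2u_2&=(b|u_1|^2+a_2|u_2|^2)u_2+c\,u_1^2\ol{u_2}
\end{aligned}
\right.
\]
is defocusing. At the standing wave $(z_1,0)$, the map $L$ has the eigenvalues $0$ and $\pm|z_1|^2\sqrt{c^2-(b-a_1)^2}$. So this wave is unstable exactly when $|b-a_1|<|c|$. For $(a_1,b,c)=(3\lambda_1,2\lambda_6,\lambda_6)$, this is the negative case of the trichotomy for \eqref{E:tri}. Likewise, $(0,z_2)$ is unstable exactly when $|b-a_2|<|c|$.

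A standing wave with $z_1z_2\ne0$ must have $\ol{z_1}^2z_2^2\in\R$ and
\[
(a_1-b\mp c)|z_1|^2=(a_2-b\mp c)|z_2|^2 .
\]
Consequently, if $a_1<b-|c|$ and $b+|c|<a_2$, then there is no unstable standing wave. By Theorem \ref{T:two}, the profile of every solution with $u_0\in\Sigma$ is then asymptotic in $L^2(\R)$ to a solution of the limit ODE system.

\end{document}
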